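\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\renewcommand{\AA}{\mathscr{A}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\PP}{\mathscr{P}}
\newcommand{\RR}{\mathscr{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\partial}
\renewcommand{\d}{{\rm d}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Non-uniqueness for thin film equations]{Thin film equations with linear mobility: non-uniqueness of classical solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Thin film equation, Non-uniqueness, Gradient flow, Minimizing movements, Hele-Shaw cell}
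\subjclass[2020]{35A02, 35K65, 35K30, 35B09, 76A20}
\begin{abstract}
We prove that uniqueness fails for the thin film equation $\de_tu+\de_x(u\,\de_x^3u)=0$ and for its analogues of any higher even order. From one initial datum on the circle, positive except at one non-degenerate zero, we construct a continuum of solutions that are smooth and strictly positive on a common time interval $(0,T]$. On the line we obtain a continuum of global weak solutions with zero contact angle, each of them a limit of Wasserstein minimizing movements.
\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the uniqueness of non-negative solutions of
\begin{equation}\label{equation}
\begin{cases}
\de_t u-\de_x(u\,\de_x\LL_s u)=0 &\mbox{in }(0,T)\times\Omega,\\
u(0,\cdot)=u_0 &\mbox{in }\Omega,
\end{cases}
\end{equation}
where $\Omega$ is the line $\R$ or the circle $\T=\R/\mathbb Z$, $s$ is a positive integer and $\LL_s:=(-\de_x^2)^s$. For $s=1$ this is the thin film equation with linear mobility, which describes a neck of fluid in a Hele-Shaw cell \cite{CDGKSZ93,CENV18}.

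Non-negative weak solutions were first constructed by Bernis and Friedman \cite{BF90}. The Wasserstein gradient flow structure for $s=1$ is studied in \cite{O98,GO01,MMS09}, and Lisini \cite{L20} used this structure to prove existence for every real $s>0$ and in every dimension.

Much less is known about uniqueness. For $s=1$, Beretta, Bertsch and Dal Passo \cite{BBD95} showed that it fails for weak solutions when no condition is imposed on the contact angle; see also the formal analysis in \cite{KB01}. The question has therefore been posed for the solutions of \cite{BBD95,BP96}, which satisfy entropy estimates, belong to $L^2((0,T);H^2)$ and have zero contact angle. Uniqueness is known in classes of solutions with a regular non-degenerate free boundary \cite{GKO08,GK10,J15}, and for a Dirac mass as initial datum \cite{MMT18}. We also refer to \cite{TC26} for recent work on contact points and uniqueness. For $s\in(0,1)$ the question is left open in \cite{SV20}.

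We show that the answer is negative for every integer $s\geq1$, even among solutions that are classical and strictly positive for $t>0$.

\subsection*{The gradient flow setting and the main result}

Let $(\PP_2(\R),W)$ be the space of probability measures with finite second moment, with the $2$-Wasserstein distance, and let $\FF_s(u):=\frac12\|\de_x^su\|_{L^2}^2$. Given $u_0\in H^s(\R)\cap\PP_2(\R)$, the scheme of \cite{JKO} for $\FF_s$ converges along a subsequence of time steps, by \cite[Theorem 1.1]{L20}. We call any limit curve a \emph{minimizing movement} from $u_0$. It is a \emph{weak solution}, by which we mean that $u(0)=u_0$,
\[
u\in AC^2([0,+\infty);(\PP_2(\R),W))\cap L^\infty((0,+\infty);H^s)\cap L^2_{loc}([0,+\infty);H^{s+1}),
\]
and, for every $\varphi\in C^\infty_c((0,+\infty)\times\R)$,
\begin{equation}\label{weak}
\int_0^{+\infty}\!\!\int_\R\big(u\,\de_t\varphi-\de_x^{s+1}u\;\de_x^s(u\,\de_x\varphi)\big)\,\d x\,\d t=0.
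\end{equation}

Our solutions are labelled by the set $\Sigma$ of the solutions $\sigma:(0,1]\to[0.99,1.01]$ of
\begin{equation}\label{ode}
t\,\sigma\,\frac{\d\sigma}{\d t}=3\big(10^{-4}-(\sigma-1)^2\big).
\end{equation}
The constants $0.99$ and $1.01$ belong to $\Sigma$, and $\sigma\mapsto\sigma(1)$ is a bijection of $\Sigma$ onto $[0.99,1.01]$.

\begin{theorem}\label{th:main}
Let $s\geq1$ be an integer. There exist a smooth curve $t\mapsto X(t)$ with $X(0)=0$, and a function $g(x)=x^2+O(x^3)$, of class $C^{6s-1,1}$ near $x=0$ and analytic for $x\neq0$, with the following properties. Let $u_0\in H^s(\Omega)$ be non-negative and equal to $g$ in a neighbourhood of $0$.
\begin{itemize}
\item[i)] {\bf Classical solutions on the circle.} Let $\Omega=\T$ and $u_0>0$ on $\T\setminus\{0\}$. There is $T>0$ such that, for every $\sigma\in\Sigma$, problem \eqref{equation} has a solution
\[
u^\sigma\in C([0,T];H^s(\T))\cap C^\infty((0,T]\times\T),\qquad u^\sigma>0\ \mbox{ on }(0,T]\times\T .
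\]
\item[ii)] {\bf Weak solutions on the line.} Let $\Omega=\R$ and $u_0\in\PP_2(\R)$. For every $\sigma\in\Sigma$ there is a weak solution $u^\sigma$. It is a locally uniform limit of minimizing movements whose initial data converge to $u_0$ in $H^s(\R)$ and in $(\PP_2(\R),W)$.
\item[iii)] {\bf Non-uniqueness.} In both cases
\begin{equation}\label{asympt}
u^\sigma(t,X(t))=t^6\big(\sigma(t)^2+O(t^{1/5})\big)\qquad\mbox{as }t\to0^+,
\end{equation}
and if $\sigma_1\neq\sigma_2$, then $u^{\sigma_1}(t)\neq u^{\sigma_2}(t)$ for all small $t>0$.
\end{itemize}
\end{theorem}

The function $g$ is given by a finite recursion. For $s=1$,
\[
g(x)=x^2-6x^3+10x^4+\frac{\pi}{21600}\,x^5|x|+O(x^7).
\]

The solutions in i) have no free boundary for $t>0$, and they satisfy the dissipation identities for $\FF_s$ and for $\int u\log u$ from time $0$. Conditions on contact angles, energy or entropy therefore cannot select one of them. Each $u^\sigma$ is the limit of its time translates, which are classical solutions with smooth positive data. Hence the classical solution map has no continuous extension to $u_0$. Viewing $u^\sigma$ as a function on $\T^d$ that depends on one variable, we get non-uniqueness for $\de_tu=\mathrm{div}(u\nabla(-\Delta)^su)$ on $\T^d$ for every $d$.

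We do not treat non-integer $s$. We also do not decide whether the discrete scheme, started exactly from $u_0$, has more than one limit curve.

The mechanism is the following. Two portions of fluid touch at a moving point, and their pressures differ by a small amount $\kappa$. If they are joined by a neck of profile $\ell^2+y^2$, the flux through the neck is $J=\kappa\ell/\pi$. The cubic term of $g$ makes the two sides asymmetric, and for this reason the flux changes the height $\ell^2$ at a rate proportional to $J$. The resulting equation for $\ell^2$ contains a square root, as in Peano's example, and it reduces to \eqref{ode}.

To make this rigorous we use a M\"obius change of variable which absorbs the asymmetry (Section \ref{sec:prel}). The equation becomes
\[
\de_\tau\Psi+m\,\LL_{s+1}\Psi=0,\qquad m\approx y^2+\de_y\Psi-(2s+1)\Psi .
\]
The flux now acts on the even part of $\Psi$, and it changes the height of the neck through the last term of $m$. In Section \ref{sec:approx} we construct an approximate solution for each $\sigma$, all with the same initial value. In Section \ref{sec:estimates} we control the error by two weighted energy estimates, one for the whole error and a finer one for its odd part.

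Some ingredients are classical. Parabolic necks carrying an almost constant flux appear in the formal analysis of pinch-off \cite{DGKZ93}. The M\"obius covariance of higher derivatives is Bol's identity \cite{B49}. Starting exact solutions from an approximate one, at times tending to the singular time, is a device used by Merle \cite{M90}. Non-uniqueness for degenerate equations in non-divergence form is known at second order, for $\de_tu=u\Delta u$ \cite{DL87}.

\section{Notation and preliminary results}\label{sec:prel}

\subsection{Solutions with finite energy}
Set $V[u]:=-\de_x\LL_su$. An \emph{energy solution} on $[t_0,t_1]$ is a continuous function $u\geq0$, of constant finite mass and with $u(t_0)\in H^s(\Omega)$, such that $\de_tu+\de_x(uv)=0$ in the sense of distributions, where $v=V[u]$ in $\{u>0\}$ and
\begin{equation}\label{energy}
\sup_t\FF_s(u(t))\leq\FF_s(u(t_0)),\qquad \int_{t_0}^{t_1}\!\!\int_\Omega uv^2\,\d x\,\d t\leq2\FF_s(u(t_0)).
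\end{equation}

\begin{lemma}\label{lemma:basic}
The following assertions hold.
\begin{itemize}
\item[a)] Let $u$ be an energy solution with $\|u(t_0)\|_{L^1}+\|u(t_0)\|_{H^s}\leq\Lambda$. Then $u$ is bounded in $L^\infty_tH^s_x$ and in $C^{1/8}_{t,x}$ in terms of $\Lambda$. It is smooth in $\{u>0,\ t>t_0\}$, with interior estimates depending on $\Lambda$ and on a local lower bound for $u$.
\item[b)] A positive datum in $H^s(\T)$ has a positive energy solution, which can be continued as long as it stays bounded away from zero.
\item[c)] A minimizing movement from $u_0$ is an energy solution. Its norm in $L^2((0,T);H^{s+1})$ is bounded in terms of $T$, $\|u_0\|_{H^s}$ and $\int x^2u_0\,\d x$.
\end{itemize}
\end{lemma}

\begin{proof}
Mass and energy bound the $H^s$ norm, so $uv$ is bounded in $L^2_{t,x}$. By the continuity equation,
\[
\|u(t)-u(t')\|_{L^2}^2\leq\|\de_x(u(t)-u(t'))\|_{L^2}\Big\|\int_{t'}^tuv\Big\|_{L^2}\leq C|t-t'|^{1/2}.
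\]
Interpolation with the $H^1$ bound gives the H\"older estimate. In $\{u>0\}$ a local primitive $M$ of $u$ is a strong solution of $\de_tM+u\,\LL_{s+1}M=0$, and parabolic regularity completes the proof of a).

Point b) is the standard local theory for positive data, see \cite{BF90}. It follows from a) by approximation with smooth positive data.

In c), the $H^{s+1}$ bound, the energy bound and the bound $2\FF_s(u_0)$ for the integral of the squared metric derivative are in \cite[proofs of Theorem 3.3 and Lemma 4.6]{L20}. By \cite[Theorem 8.3.1]{AGS}, the continuity equation holds with a field $v$ satisfying \eqref{energy}. Comparing it with \eqref{weak}, for a.e.\ $t$ we have
\[
\int uv\phi\,\d x=-\int\de_x^{s+1}u\;\de_x^s(u\phi)\,\d x
\]
for all $\phi\in C_c^\infty(\R)$ with zero mean. Translating a compensating bump to infinity removes the condition on the mean. By density we can take $\phi=\psi/u$ with $\psi\in C^\infty_c(\{u(t)>0\})$. This gives $v=V[u]$ in $\{u>0\}$.
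\end{proof}

\subsection{A change of variables}
For $|y|<1$ we set $\rho:=1+y$ and $Y:=y/\rho$.

There is a polynomial $Q$ with $Q(0)=1$, divisible by $\rho^{2s+2}$, in the span of
\[
1,\ y^2,\ y^4,\ \ldots,\ y^{4s+2}\quad\mbox{and}\quad y^{4s+1}.
\]
Indeed, the conditions $(y\de_y)^jQ(-1)=0$, $0\leq j\leq2s+1$, form a Vandermonde system for the $2s+2$ free coefficients. Let $\bar m:=y^2Q$ and let $\bar m_e$ be its even part. Then
\begin{equation}\label{mbar}
\bar m=\bar m_e+O(|y|^{4s+3}),\qquad \bar m_e=y^2+O(y^4).
\end{equation}
Since $y^j\rho^{-2s-2}=Y^j(1-Y)^{2s+2-j}$, the function $\bar u(Y):=\rho^{-4s-4}\bar m(y)$ is a polynomial in $Y$ of degree at most $2s+2$. Hence $V[\bar u]=v_0+v_1Y$ for two constants $v_0,v_1$. For $s=1$ one finds
\[
Q=1-5y^2+15y^4+16y^5+5y^6,\qquad\bar u=Y^2-6Y^3+10Y^4.
\]

We introduce a new time $\tau$ by
\[
\lambda(\tau):=e^{v_1\tau},\qquad t(\tau):=\int_0^\tau\lambda^{2s+3},\qquad X(t(\tau)):=v_0\int_0^\tau\lambda ,
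\]
and we associate with a function $u$ the function
\begin{equation}\label{defm}
m(\tau,y):=\rho^{4s+4}\lambda(\tau)\,u\big(t(\tau),X(t(\tau))+\lambda(\tau)Y\big).
\end{equation}
From now on a prime or $\de$ denotes $\de_y$, and
\[
\LL:=(-\de^2)^{s+1},\qquad \AA\Psi:=\rho^{2s+5}\Psi'-(2s+1)\rho^{2s+4}\Psi .
\]

\begin{lemma}\label{lemma:change}
Let $u$ be an energy solution such that $m>0$ on $[\tau_0,\tau_1]\times[-R,R]$ and $m(\tau_0)=\bar m+\AA\Psi_0$. Then on this rectangle there is $\Psi\in H^1_\tau L^2_y\cap L^2_\tau H^{2s+2}_y$ with $\Psi(\tau_0)=\Psi_0$ and
\begin{equation}\label{eqPsi}
\de_\tau\Psi+m\,\LL\Psi=0,\qquad m=\bar m+\AA\Psi .
\end{equation}
\end{lemma}

\begin{proof}
The function $\tilde u(\tau,Y):=\lambda u(t,X+\lambda Y)$ solves the continuity equation with velocity $V[\tilde u]-v_0-v_1Y=V[\tilde u-\bar u]$. Therefore
\[
M:=\rho^{-2s-1}\Psi_0-\int_{\tau_0}^\tau\tilde u\,V[\tilde u-\bar u]
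\]
satisfies $\de_YM=\tilde u-\bar u$ and $\de_\tau M+\tilde u\,(-\de_Y^2)^{s+1}M=0$. Let $\Psi:=\rho^{2s+1}M$. Since $\de_Y=\rho^2\de$, we have $\rho^{4s+4}\de_YM=\AA\Psi$. Moreover
\[
\de_Y^{2s+2}(\rho^{-2s-1}\Psi)=\rho^{2s+3}\de^{2s+2}\Psi ,
\]
because the two operators have the same leading coefficient and both annihilate the polynomials in $y$ of degree at most $2s+1$. This gives \eqref{eqPsi}. The regularity of $\Psi$ follows from \eqref{energy}.
\end{proof}

\subsection{The neck and the weights}
For $\sigma\in\Sigma$ and $\mu:=1-10^{-4}$ we define
\[
\ell:=\tau^3\sigma(\tau),\qquad\kappa:=\frac{12\pi}{2s+1}\,\tau^2,\qquad J:=\frac{\kappa\ell}{\pi}.
\]
Equation \eqref{ode} says that $\de_\tau(\ell^2)=12\tau^2\ell-6\mu\tau^5$. Thus $0<\de_\tau\ell\leq4\tau^2$ and
\begin{equation}\label{peano}
\ell^2=(2s+1)\int_0^\tau J-\mu\tau^6 .
\end{equation}
Given $\eps\in(0,1]$, for small $\tau>0$ and $|y|$ we set
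\[
w:=\tau+(\eps y)^{2s},\qquad r:=w^{1/(2s)},\qquad z:=\sqrt{y^2+\ell^2},\qquad L:=|\log w| .
\]
Constants denoted by $C_0$ depend only on $s$. The constants $c$, $C$ and those in $O(\cdot)$ may also depend on $\eps$. None of them depends on $\sigma$. We will often use
\begin{equation}\label{weights}
cw^3\leq z\leq Cr,\qquad r\geq w^{1/2},\qquad|\log z|\leq CL,\qquad\|z^{-j}\|_{L^2_y}\leq C\tau^{3/2-3j}
\end{equation}
for $j=1,2,3$. Since $z^{-2}\leq Cw^{-3.6}|y|^{-0.8}$, we also have
\begin{equation}\label{weights2}
\|L^2w^2/z\|_{L^2_y}\leq C .
\end{equation}

Finally, with norms in $L^2(-\delta,\delta)$, we have the Hardy inequality
\begin{equation}\label{hardy}
\sum_{j=0}^s\delta^{j-s}\|\de^j\psi\|\leq C_0\big(\|y\,\de^{s+1}\psi\|+\delta^{-s}\|\psi\|\big).
\end{equation}
To see it for $\delta=1$, use $\int_{-1}^1\phi^2=\phi(1)^2+\phi(-1)^2-2\int_{-1}^1y\phi\phi'$ with $\phi=\de^s\psi$, and bound $\phi(\pm1)$ by interpolation on $\{1/2<|y|<1\}$. The general case follows by scaling.

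\section{Approximate solutions}\label{sec:approx}

We set $m_e:=\ell^2+\bar m_e$. This function is even in $y$, increasing in $\tau$, and equal to $z^2+O(y^4)$.

\begin{proposition}\label{prop:approx}
There is $R_0>0$, depending only on $s$, and for every $\sigma\in\Sigma$ a function $\Psi_a$ on $(0,R_0]\times[-R_0,R_0]$, of class $C^1$ in $\tau$ and $C^{2s+2}$ in $y$, with the following properties. The function $m_a:=\bar m+\AA\Psi_a$ is positive, and
\begin{align}
m_a&=m_e+O(Lw^2z^2),\label{A1}\\
\LL\Psi_a&=J/z^2+O(w^2/r),\label{A2}\\
\RR:=\frac{\de_\tau\Psi_a}{m_a}+\LL\Psi_a&=\RR_e+O(L^2w^7/z^2),\label{A3}
\end{align}
where $\RR_e$ is even in $y$ and $|\RR_e|\leq CLw^5/r^2$. As $\tau\to0$, $\Psi_a(\tau)$ converges in $H^{s+1}$, uniformly in $\sigma$, to a function $\Psi_a(0)\in C^{6s,1}$ that is analytic for $y\neq0$ and does not depend on $\sigma$.
\end{proposition}

\begin{proof}
Different values of $\eps$ give comparable weights, so we can take $\eps=1$. We define
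\[
\Psi_a:=\Phi+K-\int_0^\tau J-\mu\Theta,
\]
where $\Phi$, $K$ and $\Theta$ are constructed in the first three steps.

\emph{Step 1: two films in contact.} Let $c_s:=(-1)^{s+1}/(2(2s+1)!)$. For each sign we look for a formal power series in $(\tau,y)$,
\[
\Phi^\pm=\pm c_s\kappa\,y^{2s+1}+\sum_{j\geq2s+2}\phi_j^\pm(\tau)y^j,\qquad
\LL\Phi^\pm=-\frac{\de_\tau\Phi^\pm}{\bar m+\AA\Phi^\pm}.
\]
The denominator is $y^2$ times an invertible series. The coefficient of $y^j$ on the right involves only the coefficients of $y^i$ in $\Phi^\pm$ with $i\leq j+2$, while on the left it is a non-zero multiple of $\phi^\pm_{j+2s+2}$. So the series is determined recursively. The right-hand side is divisible by $y^{2s-1}$, hence $\phi_j^\pm=0$ for $2s+2\leq j\leq4s$.

Give degree $1$ to $y$ and degree $2s$ to $\tau$. By induction, all monomials of $\Phi^\pm$ have degree at least $6s+1$. We discard those of degree larger than $16s+2$, keep the name $\Phi^\pm$ for the resulting polynomials, and set $\Phi:=\Phi^\pm$ for $\pm y\geq0$. With $m_\Phi:=\bar m+\AA\Phi$, counting degrees gives, for $\pm y>0$,
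\begin{equation}\label{Phi}
|\AA\Phi|\leq Cw^2y^2,\qquad
\frac{|\de_\tau\Phi|}{m_\Phi}+|\LL\Phi^\pm|\leq C\frac{w^2}r,\qquad
\Big|\frac{\de_\tau\Phi}{m_\Phi}+\LL\Phi^\pm\Big|\leq Cw^7 .
\end{equation}
For the last bound, note that the expression is analytic near the origin and that its Taylor series has no monomials of degree less than $14s$. The function $\Phi$ does not depend on $\sigma$.

\emph{Step 2: the neck.} In the upper half plane let
\[
f(\zeta):=\frac{2ic_s}{\pi}\,\zeta^{2s+1}\log(-i\zeta),\qquad K:=\kappa\,\Re\big(f(y+i\ell)-f(y)\big),
\]
with the principal branch of the logarithm. Then $K$ is even in $y$, $\Re f(y)=c_s|y|^{2s+1}$, and $\LL\Re f(y+i\ell)=\ell/(\pi z^2)$. Consequently $\Phi+K$ is of class $C^{2s+2}$ in $y$, and
\begin{equation}\label{PhiK}
\LL(\Phi+K)=\LL\Phi^\pm+J/z^2\qquad\mbox{for }\pm y\geq0.
\end{equation}
From $|f^{(j)}(\zeta)|\leq C|\zeta|^{2s+1-j}|\log|\zeta||$ for $j=1,2$, we obtain
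\begin{equation}\label{K}
|\AA K|\leq CL\tau^5z,\qquad|\de_\tau K|\leq CL\tau^4z^{2s}.
\end{equation}

\emph{Step 3: the term $\mu\tau^6$ in \eqref{peano}.} Let $\vartheta_0:=y$. For $0\leq j\leq5$ we solve
\[
\bar m_e\LL\vartheta_{j+1}=-(6-j)\vartheta_j\qquad\mbox{for }y\neq0
\]
by termwise integration. This gives $\vartheta_j=y^{2sj+1}(p_j\log|y|+q_j)$, with $p_j$, $q_j$ even and analytic. The sum
\[
\Theta_0:=\sum_{j=0}^6\tau^{6-j}\vartheta_j=\tau^6y+P_1\log|y|+P_2
\]
solves $\de_\tau\Theta_0+\bar m_e\LL\Theta_0=0$ for $y\neq0$. Here $P_1$, $P_2$ are analytic, $|\de_\tau P_i|\leq Cw^5z$, and $|\de^jP_i|\leq Cw^5z^{2s+1-j}$ for $j\leq2s+2$. We define
\[
\Theta:=\tau^6y+P_1\log z+P_2 .
\]
Using $|\de_\tau\log z|\leq C\tau^5/z^2$ and $|\de^j\log z|\leq Cz^{-j}$ for $j\geq1$, we get
\begin{equation}\label{Theta1}
|\AA\Theta-\tau^6|+|\de_\tau\Theta|+z^2|\LL\Theta|\leq CLw^5z .
\end{equation}
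We claim that
\begin{equation}\label{Theta2}
|\de_\tau\Theta+m_e\LL\Theta|\leq CLw^5\ell .
\end{equation}
For $|y|\leq\ell$ this follows from \eqref{Theta1}. For $|y|\geq\ell$ we write $\Theta-\Theta_0=P_1\log(z/|y|)$ and use $|\de^j\log(z/|y|)|\leq C\ell z^{-1-j}$. This gives $|(\de_\tau+\bar m_e\LL)(\Theta-\Theta_0)|\leq Cw^5\ell$. The remaining term $\ell^2\LL\Theta$ is bounded by \eqref{Theta1}.

\emph{Step 4: conclusion.} By \eqref{peano}, \eqref{K} and \eqref{Theta1},
\begin{equation}\label{ma}
m_a=m_\Phi+\ell^2+O(Lw^5z).
\end{equation}
With \eqref{mbar}, \eqref{Phi} and $w^3\leq Cz$, this proves \eqref{A1}, and $m_a>0$ if $R_0$ is small. Formula \eqref{A2} follows from \eqref{Phi}, \eqref{PhiK} and $|\LL\Theta|\leq CLw^2$. Next,
\[
\RR=\Big(\frac{\de_\tau\Phi}{m_a}+\LL\Phi^\pm\Big)+\Big(\frac{\de_\tau K-J}{m_a}+\frac J{z^2}\Big)-\mu\Big(\frac{\de_\tau\Theta}{m_a}+\LL\Theta\Big).
\]
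By \eqref{ma}, $|m_a-m_\Phi|\leq CLw^5r$. So the first bracket is $O(Lw^7/z^2)$ by \eqref{Phi}. In the other two brackets the numerators are $O(Lw^5)$, and by \eqref{A1} we can replace $m_a$ by $m_e$ at a cost $O(L^2w^7/z^2)$. After this replacement the third bracket is $O(Lw^8/z^2)$ by \eqref{Theta2}, and the second is an even function $\RR_e$ with
\[
|\RR_e|\leq C(L\tau^4z^{2s-2}+J)\leq CLw^5/r^2 .
\]

Finally, $\|K(\tau)\|_{H^{s+1}}\leq C\tau^2$. By dominated convergence, $\Psi_a(\tau)$ tends in $H^{s+1}$ to $\Psi_a(0):=\Phi(0,\cdot)-\mu\vartheta_6$. The regularity of this limit follows since $\Phi^\pm(0,\cdot)$ are polynomials divisible by $y^{6s+1}$.
\end{proof}

We denote by $U^\sigma(t,x)$ the function that corresponds to $m_a$ through \eqref{defm}. The function $g$ of Theorem \ref{th:main} is $g:=U^\sigma(0,\cdot)$, which does not depend on $\sigma$.

\section{Estimates on the error, convergence and non-uniqueness}\label{sec:estimates}

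In this section we prove the following stability result, which is uniform in the starting time, and we deduce Theorem \ref{th:main} from it.

\begin{proposition}\label{prop:stab}
For every $\Lambda>0$ and $R_1\in(0,R_0]$ there are $R\in(0,R_1]$ and $\tau_*>0$ with the following property. Let $\sigma\in\Sigma$ and $0<\tau_0<\tau_1\leq\tau_*$. Let $u$ be an energy solution on $[t(\tau_0),t(\tau_1)]$ with
\[
\|u(t(\tau_0))\|_{L^1}+\|u(t(\tau_0))\|_{H^s}\leq\Lambda,\qquad m(\tau_0)=m_a(\tau_0)\ \mbox{ on }[-R,R].
\]
Then, for $\tau\in[\tau_0,\tau_1]$ and $|y|\leq R$,
\begin{equation}\label{stab}
m(\tau,y)\geq\tfrac12z^2,\qquad|m(\tau,0)-\ell(\tau)^2|\leq C\tau^{6.2}.
\end{equation}
\end{proposition}

We will choose first $\eps\leq10^{-4}$, depending only on $s$, then $R$, and then $\tau_*$. We write $o(1)$ for a quantity that, for fixed $\eps$ and $\Lambda$, is as small as we wish when $R$ is small and $\tau_*$ is small depending on $R$, uniformly in $\sigma$, $\tau_0$, $\tau_1$ and $u$. Unless otherwise stated, integrals in $y$ are over $(-R,R)$ and integrals in $\tau$ are over $(\tau_0,\tau_1)$.

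\subsection{The equation for the error}
Assume for the moment that $m>0$ on $[\tau_0,\tau_1]\times[-R,R]$, and let $\Psi$ be given by Lemma \ref{lemma:change} with $\Psi_0=\Psi_a(\tau_0)$. Fix an even function $\chi\in C_c^\infty(-R,R)$ with $0\leq\chi\leq1$ and $\chi=1$ on $[-R/2,R/2]$. We set
\[
E:=\chi\,(\Psi-\Psi_a),\qquad e:=\AA E,\qquad e_0:=e(\tau,0)=E'(\tau,0)-(2s+1)E(\tau,0),
\]
and we extend $E$ by zero. Note that $E(\tau_0)=0$ and that $m=m_a+e$ for $|y|\leq R/2$.

By Lemma \ref{lemma:basic} a), as $\tau_*\to0$ both $m$ and $m_a$ converge uniformly to $m_a(0,\cdot)$, which is positive for $y\neq0$. So we can assume that
\begin{equation}\label{annulus}
|m-m_a|\leq w^2z^2\qquad\mbox{for }R/2\leq|y|\leq R.
\end{equation}
On this set, by \eqref{energy}, $\de_\tau(\Psi-\Psi_a)$ and $\LL(\Psi-\Psi_a)$ are bounded in $L^2_{\tau,y}$ in terms of $\Lambda$ and $R$. Hence, as $\tau_*\to0$, $\Psi-\Psi_a$ tends to zero there in $L^2_{\tau,y}$ and, by interpolation, in $L^2_\tau H^{2s+1}_y$.

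From \eqref{eqPsi} we obtain
\begin{equation}\label{eqE}
\frac{\de_\tau E}m+\LL E+h=0,\qquad h:=\frac{e\,\LL\Psi_a}{m}+\chi\frac{m_a}m\RR+S,
\end{equation}
where $S$ collects the commutators of $\chi$ with $\LL$ and with $\AA$. It is supported in $\{R/2\leq|y|\leq R\}$, and by the preceding remarks
\begin{equation}\label{S}
\|w^{-10}S\|_{L^2_{\tau,y}}=o(1).
\end{equation}

Let $E_o$ be the odd part of $E$ in $y$. We measure the error by
\begin{align*}
\GG(\tau)^2&:=\int w^{-10}\Big(\frac{(\de^{s+1}E)^2}{w}+\frac{(\de_\tau E)^2}{z^2}+z^2(\LL E)^2\Big)\d y\\
&\qquad+\int w^{-14.8}\Big((\de^{s+1}E_o)^2+\frac{E_o^2}{wz^2}\Big)\d y,\\
\NN^2&:=\sup_{[\tau_0,\tau_1]}\int\Big(w^{-10}(\de^{s+1}E)^2+w^{-14.8}\frac{E_o^2}{z^2}\Big)\d y+\int\GG^2\,\d\tau .
\end{align*}
In Lemmas \ref{lemma:point}--\ref{lemma:low} we assume that $\NN\leq1$, and our aim is to show that $\NN\leq1/2$. We set $B(\tau):=(1+\GG(\tau))^{1/2}$, so that $\int B^4\,\d\tau\leq4$.

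\subsection{Pointwise bounds}

\begin{lemma}\label{lemma:point}
We have
\begin{gather}
|E'(\tau,y)-E'(\tau,0)|\leq Cw^5\min\{|y|^{1/2},B|y|\},\label{P1}\\
|E_o|\leq CBw^{7.4}|y|,\qquad|E'(\tau,0)|\leq C\min\{\tau^{6.2},B\tau^{7.4}\}.\label{P2}
\end{gather}
\end{lemma}

\begin{proof}
Fix $(\tau,y)$. Let $\delta:=\max\{|y|,\tau^{1/(2s)}\}$ and $\theta:=\delta^{2s}$, so that $\theta\leq Cw(\tau,y)$. We take norms on $(-\delta,\delta)$. There $w\leq2\theta$ and $z\leq C\delta$ at all times up to $\tau$.

We have $\|\de^{s+1}E\|_{L^2}\leq C\theta^5$. Integrating $\de_\tau E$ in time gives
\[
\|E\|_{L^2}\leq C\delta\theta^5\tau^{1/2}\leq C\theta^5\delta^{s+1}.
\]
By interpolation $\|E''\|_{L^2}\leq C\theta^5$, and $\|E''\|_{L^\infty}\leq C\theta^5$ if $s\geq2$. If $s=1$, \eqref{hardy} gives
\[
\|E''\|_{L^\infty}^2\leq C\|E''\|_{L^2}\big(\|E'''\|_{L^2}+\delta^{-1}\|E''\|_{L^2}\big)\leq C\theta^{10}\GG .
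\]
This proves \eqref{P1}.

Let $\psi:=E_o/y=\int_0^1E_o'(\eta y)\,\d\eta$, so that $\psi(0)=E'(\tau,0)$. By Minkowski's inequality, $\|\de^s\psi\|_{L^2}\leq\|\de^{s+1}E_o\|_{L^2}$ on any symmetric interval. The length $\delta_1:=\tau^{2.4/s}$ lies between $\ell$ and $\tau^{1/(2s)}$. Therefore
\[
\sup_{(-\delta_1,\delta_1)}|\psi|\leq C\delta_1^{s-1/2}\|\de^s\psi\|_{L^2(-\delta_1,\delta_1)}+C\delta_1^{-1/2}\|\psi\|_{L^2(\delta_1/2,\delta_1)}
\leq C\frac{\tau^{7.4}}{\delta_1^{1/2}}\leq C\tau^{6.2}.
\]
Using this bound on $(-\ell,\ell)$, and returning to the interval $(-\delta,\delta)$, we get
\[
\|\psi\|_{L^2}\leq C\|E_o/z\|_{L^2}+C\tau^{7.7}\leq C\min\{\theta^{7.4},\theta^{7.9}\GG\}+C\tau^{7.7}.
\]
Thus $\|\psi\|_{L^2}\leq C\min\{\theta^{7.4},\theta^{7.65}B\}$. Since $\|\de^s\psi\|_{L^2}\leq C\theta^{7.4}\GG$ and $\delta^{-1/2}\leq\theta^{-1/4}$,
\[
\|\psi\|_{L^\infty}\leq C\|\psi\|_{L^2}^{1-\frac1{2s}}\|\de^s\psi\|_{L^2}^{\frac1{2s}}+C\delta^{-1/2}\|\psi\|_{L^2}\leq C\theta^{7.4}B .
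\]
This proves \eqref{P2}.
\end{proof}

The value $E(\tau,0)$ is the error in the mass that has crossed the neck, and we need an explicit constant in its estimate. Let $\langle\cdot\rangle$ be the average with respect to the probability measure $\d\nu:=\d\eta/(\pi(1+\eta^2))$ on $\R$. We define
\begin{gather*}
G(\tau,\eta):=(\de_\tau E)(\tau,\ell\eta)\,\mathbf 1_{\{|\eta|\leq1/\eps\}},\qquad
\|\phi\|_*^2:=\int\frac{\pi\,\phi(\tau)^2}{\tau^{10}\ell}\,\d\tau,\\
D_1:=\|\langle G\rangle\|_*,\qquad D_2:=\big\|\langle(G-\langle G\rangle)^2\rangle^{1/2}\big\|_*,\qquad
D^2:=\iint\frac{(\de_\tau E)^2}{w^{10}z^2}\,\d y\,\d\tau .
\end{gather*}
We have $D\leq1$. Since $w=(1+o(1))\tau$ for $|y|\leq\ell/\eps$,
\begin{equation}\label{D}
D_1^2+D_2^2\leq D^2+o(1).
\end{equation}

\begin{lemma}\label{lemma:neck}
Let $b(\tau):=12E(\tau,0)/(\tau\sigma(\tau))$. Then
\[
|E(\tau,0)|\leq C\tau^7,\qquad\|b\|_*\leq\tfrac74D_1+o(1).
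\]
\end{lemma}

\begin{proof}
Let $\alpha(\tau):=\int_{-1/\eps}^{1/\eps}E(\tau,\ell\eta)\,\d\nu$ and $c_\eps:=\nu([-1/\eps,1/\eps])\geq1-10^{-4}$. By Lemma \ref{lemma:point}, $|E'|\leq C\tau^6$ for $|y|\leq\ell/\eps$. Hence
\[
\alpha=c_\eps E(\tau,0)+O(\tau^9),\qquad\de_\tau\alpha=\langle G\rangle+O(\tau^8),\qquad\alpha(\tau_0)=0.
\]
In particular $\|\de_\tau\alpha\|_*\leq D_1+o(1)$, and the first bound follows from the Cauchy--Schwarz inequality. For the second we use Hardy's inequality
\[
\int\tau^{-15}\alpha^2\,\d\tau\leq\frac1{49}\int\tau^{-13}(\de_\tau\alpha)^2\,\d\tau .
\]
As $0.99\leq\sigma\leq1.01$, it gives
\[
\|b\|_*\leq\frac{12}{7c_\eps}\,\frac{1.01^{1/2}}{0.99^{3/2}}\,D_1+o(1),
\]
and the constant is smaller than $1.7493$.
\end{proof}

By the last two lemmas,
\begin{equation}\label{e}
|e_0|\leq C\min\{\tau^{6.2},B\tau^7\},\qquad|e-e_0|\leq Cw^5\min\{|y|^{1/2},B|y|\}.
\end{equation}
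Since $z\geq cw^3$, both quantities are $O(w^{0.2}z^2)$. With \eqref{A1} and \eqref{annulus}, we obtain for $|y|\leq R$
\begin{equation}\label{m}
m=(1+o(1))z^2,\qquad|m-m_e-e_0|\leq CLw^2z^2+|e-e_0| .
\end{equation}

\begin{lemma}\label{lemma:source}
We have
\begin{equation}\label{h}
h=\frac{e_0J}{z^2(m_e+e_0)}+\chi\RR_e+h_1+S,
\end{equation}
where the first two terms are even in $y$ and
\begin{equation}\label{h1}
|h_1|\leq CB\,\frac{w^5}{z}\Big(\frac{w^2}r+\frac J{z^2}\Big)+CL^2\,\frac{w^7}{z^2}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eqE},
\[
h_1=\frac em\Big(\LL\Psi_a-\frac J{z^2}\Big)+\frac J{z^2}\Big(\frac em-\frac{e_0}{m_e+e_0}\Big)+\chi\Big(\frac{m_a}m\RR-\RR_e\Big).
\]
The first term satisfies \eqref{h1} by \eqref{A2} and $|e|\leq C(\tau^6+Bw^5z)$. By \eqref{m} and $|e_0|\leq z^2$, the second is at most $CJ(|e-e_0|z^{-4}+Lw^2z^{-2})$, and $J\leq Cw^5$. For the third we use \eqref{A3} and $|m-m_a|\leq C(w^5+w^2z^2)$, which gives $|\RR_e|\,|m-m_a|\leq CLw^7$.
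\end{proof}

\subsection{Weighted energy estimates}
The parameter $\eps$ makes the commutators with the weights small.

\begin{lemma}\label{lemma:comm}
Let $\gamma>0$. If $\eps$ is small enough, depending only on $\gamma$ and $s$, then
\begin{align*}
\Big|\int\de_\tau E\,\Big((-\de)^{s+1}(w^{-10}\de^{s+1}E)-w^{-10}\LL E\Big)\d y\Big|&\leq\gamma\GG^2,\\
\Big|\int w^{-14.8}\big(E_o\,\LL E_o-(\de^{s+1}E_o)^2\big)\,\d y\Big|&\leq\gamma\GG^2 .
\end{align*}
\end{lemma}

\begin{proof}
Let $\delta_0:=\tau^{1/(2s)}/\eps$. We split $\R$ into $(-\delta_0,\delta_0)$ and the intervals $\pm(2^i\delta_0,2^{i+1}\delta_0)$, $i\geq0$. On one of these intervals, of length $\delta$, the weight $w$ is comparable to $(\eps\delta)^{2s}$ with constants depending only on $s$. Moreover $z\leq C_0\delta$, $\ell\leq\eps\delta$, and $|\de^jw^{-p}|\leq C_0\delta^{-j}w^{-p}$ for $p\in\{10,14.8\}$ and $j\leq s+1$.

Let $\beta\in[\eps,1/4]$ and $0\leq j\leq s$. With $L^2$ norms on the interval,
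\begin{align*}
\delta^{j-s-1}\|z\,\de^j\psi\|&\leq C_0\beta\|z\,\de^{s+1}\psi\|+C_\beta\,\delta^{-s}\|\psi\|,\\
\delta^{j-s-1}\|\de^j\psi\|&\leq\beta\|\de^{s+1}\psi\|+C_\beta\,\delta^{-s}\|\psi/z\|,
\end{align*}
where $C_\beta$ depends only on $\beta$ and $s$. The second inequality is ordinary interpolation, and so is the first on $\{|y|\geq\beta\delta\}$. On $\{|y|\leq\beta\delta\}$ the first follows from $z\leq2\beta\delta$ and \eqref{hardy}.

We expand the two integrals in the statement by the Leibniz rule, after $s+1$ integrations by parts in the second one. We apply the two inequalities to $\psi=\de^{s+1}E$ and to $\psi=E_o$ respectively, and we use $\delta^{-s}\leq C_0\eps^sw^{-1/2}$. Summing over the intervals, both integrals are at most $C_0(\beta+C_\beta\eps^s)\GG^2$. It remains to choose $\beta$ and then $\eps$.
\end{proof}

\begin{lemma}\label{lemma:high}
The terms of $\NN^2$ with the weight $w^{-10}$ are bounded by $C_0(\gamma+\eps)+o(1)$.
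\end{lemma}

\begin{proof}
We multiply \eqref{eqE} by $w^{-10}\de_\tau E$. The regularity in Lemma \ref{lemma:change} justifies the integration by parts, and Lemma \ref{lemma:comm} gives
\begin{equation}\label{high}
\begin{aligned}
\frac12\frac{\d}{\d\tau}\int\frac{(\de^{s+1}E)^2}{w^{10}}\,\d y+5\int\frac{(\de^{s+1}E)^2}{w^{11}}\,\d y&+\int\frac{(\de_\tau E)^2}{w^{10}m}\,\d y\\
&\leq-\int\frac{h\,\de_\tau E}{w^{10}}\,\d y+\gamma\GG^2 .
\end{aligned}
\end{equation}
In the first term of \eqref{h} we split the numerator according to the definition of $e_0$. Since $(2s+1)JE(\tau,0)=b\ell^2$, we can write
\[
h=-(1+o(1))\frac{b\ell^2}{z^4}+h_2,\qquad|h_2|\leq CB\tau^{7.4}\frac J{z^4}+|\RR_e|+|h_1|+|S| .
\]
By \eqref{weights}, \eqref{weights2} and \eqref{h1}, the $L^2_y$ norms of the first three terms on the right, multiplied by $w^{-5}z$, are at most
\[
CB\tau^{-0.1},\qquad C\|L/r\|_{L^2_y}\leq C|\log\tau|\,\tau^{-1/4},\qquad CB .
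\]
As $B$ is bounded in $L^4_\tau$, these bounds and \eqref{S} give $\|w^{-5}zh_2\|_{L^2_{\tau,y}}=o(1)$.

For the main term we have $\|w^{-5}b\ell^2z^{-3}\|_{L^2_{\tau,y}}\leq\|b\|_*\leq2$, and the same norm over $\{|y|>\ell/\eps\}$ is at most $2\eps$. On $\{|y|\leq\ell/\eps\}$ we substitute $y=\ell\eta$. With $q(\eta):=(1+\eta^2)^{-1}$ we find
\[
\Big|\iint\frac{h\,\de_\tau E}{w^{10}}\,\d y\,\d\tau\Big|\leq\|b\|_*\,\|\langle qG\rangle\|_*+2\eps+o(1).
\]
Now $\langle q\rangle=1/2$ and $\langle q^2\rangle=3/8$, so the variance of $q$ is $1/8$. Hence $\|\langle qG\rangle\|_*\leq D_1/2+D_2/\sqrt8$. Moreover $D_1D_2/\sqrt8\leq D_1^2/16+D_2^2/2$. By Lemma \ref{lemma:neck} and \eqref{D},
\[
\|b\|_*\,\|\langle qG\rangle\|_*\leq\frac74\cdot\frac9{16}(D_1^2+D_2^2)+o(1)\leq\frac{63}{64}D^2+o(1).
\]
By \eqref{m}, the time integral of the third term in \eqref{high} is $D^2+o(1)$. Integrating \eqref{high} we therefore obtain
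\[
\frac12\int\frac{(\de^{s+1}E)^2}{w^{10}}\,\d y\,\Big|_{\tau=\tau_1}+5\iint\frac{(\de^{s+1}E)^2}{w^{11}}\,\d y\,\d\tau+\frac{D^2}{64}\leq\gamma+2\eps+o(1).
\]
The same holds with $\tau_1$ replaced by any earlier time, which gives the supremum. Finally, \eqref{eqE} and the decomposition of $h$ yield $\|w^{-5}z\LL E\|_{L^2_{\tau,y}}\leq C_0D+o(1)$.
\end{proof}

\begin{lemma}\label{lemma:low}
The terms of $\NN^2$ with the weight $w^{-14.8}$ are bounded by $C_0\gamma+o(1)$.
\end{lemma}

\begin{proof}
We multiply \eqref{eqE} by the odd function $w^{-14.8}E_o$. All even terms drop out of the integral, in particular the first two terms of \eqref{h}. Since $m_e$ is even in $y$ and increasing in $\tau$, Lemma \ref{lemma:comm} gives
\[
\frac12\frac{\d}{\d\tau}\int\frac{E_o^2}{w^{14.8}m_e}\,\d y+\int w^{-14.8}\Big(7.4\frac{E_o^2}{w\,m_e}+(\de^{s+1}E_o)^2\Big)\d y\leq\gamma\GG^2+I_1+I_2,
\]
where
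\[
I_1:=\int\frac{|E_o|\,|\de_\tau E|}{w^{14.8}}\Big|\frac1m-\frac1{m_e}\Big|\d y,\qquad I_2:=\int\frac{|E_o|\,|h_1+S|}{w^{14.8}}\,\d y .
\]
It is enough to show that $\int(I_1+I_2)\,\d\tau=o(1)$.

By \eqref{e} and \eqref{m},
\[
\Big|\frac1m-\frac1{m_e}\Big|\leq C\Big(\frac{Lw^2}{z^2}+\frac{B\tau^7}{z^4}+\frac{Bw^5}{z^3}\Big).
\]
Recall that $\|w^{-5}\de_\tau E/z\|_{L^2_y}\leq\GG\leq B^2$. For the first of the three terms we use $\|w^{-7.9}E_o/z\|_{L^2_y}\leq\GG$. For the other two we use \eqref{P2}. This gives
\[
I_1\leq CB^4\Big(\sup_y(Lw^{0.1})+\tau^7\|w^{-2.4}z^{-2}\|_{L^2_y}+\|w^{2.6}/z\|_{L^2_y}\Big).
\]
By \eqref{weights} and \eqref{weights2}, the last two terms in the bracket are at most $C\tau^{0.1}$ and $C\sup_yw^{0.6}$. Hence $\int I_1\,\d\tau=o(1)$.

By \eqref{S}, the contribution of $S$ to $\int I_2\,\d\tau$ is $o(1)$. By \eqref{P2} and \eqref{h1}, the contribution of $h_1$ to $I_2$ is at most
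\[
CB^2\int w^{-2.4}\Big(\frac{w^2}r+\frac J{z^2}\Big)\d y+CB\int\frac{L^2w^{-0.4}}z\,\d y\leq CB^2\tau^{-0.4}|\log\tau|^3 ,
\]
where we used $\int_\R Jz^{-2}\,\d y=\kappa$. The time integral of the right-hand side is $o(1)$, because $B^2$ is bounded in $L^2_\tau$ and $\tau^{-0.4}|\log\tau|^3\in L^2(0,1)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
We choose $\gamma$, $\eps$, $R$ and $\tau_*$, in this order, so that Lemmas \ref{lemma:high} and \ref{lemma:low} give $\NN\leq1/2$ and \eqref{m} gives $m\geq z^2/2$. These two bounds then hold on every interval $[\tau_0,\tau']\subset[\tau_0,\tau_1]$ on which $m>0$ for $|y|\leq R$ and $\NN\leq1$.

The function $m$ is continuous and $m(\tau_0)>0$. As long as $m>0$, we have $E\in C_\tau H_y^{s+1}$ by Lemma \ref{lemma:change}. So $\NN$ depends continuously on $\tau'$, and it vanishes for $\tau'=\tau_0$. By continuation the two bounds hold up to $\tau_1$. The second inequality in \eqref{stab} follows from $m(\tau,0)=m_a(\tau,0)+e_0$, \eqref{A1} and \eqref{e}.
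\end{proof}

\subsection{Solutions of the problem}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $\phi$ be a cut-off function with $0\leq\phi\leq1$, equal to $1$ near $0$ and supported in a small interval where $u_0=g$. For $\sigma\in\Sigma$ and small $t_0=t(\tau_0)>0$ we set
\[
u_{0,t_0}:=(1-\phi)u_0+\phi\,U^\sigma(t_0).
\]
If $\Omega=\R$, we restore the unit mass by adding a multiple of a fixed smooth bump supported in $\{u_0>0\}$. By Proposition \ref{prop:approx} this multiple tends to zero, and $u_{0,t_0}\to u_0$ in $H^s$ as $t_0\to0$, uniformly in $\sigma$. On the line the data agree with $u_0$ outside a fixed compact set, so they also converge in $(\PP_2(\R),W)$.

Let $u_{t_0}$ be the energy solution that starts from $u_{0,t_0}$ at time $t_0$, given by Lemma \ref{lemma:basic} b) if $\Omega=\T$ and by a minimizing movement if $\Omega=\R$. Proposition \ref{prop:stab} applies to $u_{t_0}$, with $\Lambda$ and $R_1$ independent of $t_0$ and $\sigma$. We set $T:=t(\tau_*)$.

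i) If $\tau_*$ is small, the set $\{|y|\leq R\}$ covers a fixed neighbourhood of $x=0$. Outside this neighbourhood $u_0$ has a positive lower bound. By the H\"older estimate, so does $u_{t_0}$, after a further reduction of $\tau_*$. With \eqref{stab}, this shows that $u_{t_0}$ exists up to time $T$. It also gives a positive lower bound on each compact subset of $(0,T]\times\T$, uniformly for small $t_0$.

By Lemma \ref{lemma:basic} a), along a sequence $t_0\to0$ the functions $u_{t_0}$ converge uniformly, and smoothly for $t>0$, to a positive classical solution $u^\sigma$. We have $u^\sigma(t)\to u_0$ uniformly as $t\to0$, and $\FF_s(u^\sigma(t))\leq\FF_s(u_0)$. Hence $u^\sigma(t)\to u_0$ in $H^s(\T)$.

ii) By Lemma \ref{lemma:basic}, a sequence of the minimizing movements $u_{t_0}(t_0+\cdot)$ converges to a function $u^\sigma$ with $u^\sigma(0)=u_0$. The convergence is locally uniform, and weak in $L^2_{loc}([0,+\infty);H^{s+1})$. By interpolation it is strong in $L^2_{loc}([0,+\infty);H^s_{loc})$, so \eqref{weak} passes to the limit.

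The metric derivatives are bounded in $L^2(0,+\infty)$. Thus the second moments are bounded on bounded time intervals, and the convergence is narrow at each time. By the lower semicontinuity of $W$ and $\FF_s$, the limit belongs to $AC^2([0,+\infty);(\PP_2(\R),W))$ and to $L^\infty((0,+\infty);H^s)$. So $u^\sigma$ is a weak solution.

iii) The bounds \eqref{stab} pass to the limit. Since $\tau=t+O(t^2)$, $\lambda=1+O(t)$ and $\de_\tau(\ell^2)=O(\tau^5)$, formula \eqref{defm} at $y=0$ gives \eqref{asympt}.

Equation \eqref{ode} can be written as $t\,\d\sigma/\d t=6-3\sigma-3\mu/\sigma$. On $[0.99,1.01]$ the right-hand side has Lipschitz constant less than $1/10$. By Gronwall's lemma,
\[
|\sigma_1(t)-\sigma_2(t)|\geq|\sigma_1(1)-\sigma_2(1)|\,t^{1/10}\qquad\mbox{for }0<t\leq1 .
\]
If $\sigma_1\neq\sigma_2$, for small $t$ this exceeds the error $O(t^{1/5})$ in \eqref{asympt}. Therefore $u^{\sigma_1}(t,X(t))\neq u^{\sigma_2}(t,X(t))$ for all small $t>0$.
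\end{proof}

\end{document}
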